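# The Gibbs measure of a Brownian vortex filament of zero thickness: construction and collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stochastic current of three-dimensional Brownian motion models a vortex filament. Its kinetic energy is infinite, and its Gibbs measure has so far been defined only after thickening the filament. We remove the thickness at every positive temperature. The limit does not depend on the cross-section, and its currents at different temperatures have mutually singular laws. At low temperature the filament collapses: its diameter is of order $(\beta^3T)^{-1}$, up to a logarithm. The main step is a tail bound, with the sharp exponent $3/2$, for the ground state energy of a renormalised magnetic Laplacian in three dimensions.

## 1. Introduction

Let $B$ be a standard Brownian motion in $\mathbb R^3$ started at $0$, with law $\mathbf W$. Its stochastic current is
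$$\xi(x)=\int_0^T\delta(x-B_t)\circ dB_t,\qquad \hat\xi(k)=\int_0^Te^{-ik\cdot B_t}\circ dB_t .$$
Flandoli and Tudor [1] showed that the Itô version has finite mean square $H^{-r}$ norm exactly when $r>3/2$; see also [2, 3].

The study of such currents is motivated by Chorin's statistical mechanics of vortex filaments [4]. There $\xi$ is a vorticity field, and one wants the Gibbs measure of its kinetic energy. This energy is a squared norm of order $-1$, so it is infinite.

One therefore fixes a probability density $\rho\in C_c^\infty(\mathbb R^3)$, puts $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$, and defines
$$\mathcal H^\varepsilon=\tfrac12\|\operatorname{curl}(-\Delta)^{-1}(\rho_\varepsilon*\xi)\|_2^2=\frac12\int\frac{|\hat\rho(\varepsilon k)|^2}{|k|^2}\,|\mathsf P_k\hat\xi(k)|^2\,\bar dk,$$
$$\mu^\varepsilon_{\beta,T}=(Z^\varepsilon_{\beta,T})^{-1}e^{-\beta\mathcal H^\varepsilon}\,\mathbf W .$$
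Here $\bar dk=(2\pi)^{-3}dk$, and $\mathsf P_k$ is the projection onto $k^\perp$. The Itô and Stratonovich currents have the same energy.

### Previous results

* Flandoli [5] defined the energy for cross-sections of finite Coulomb energy. Flandoli and Gubinelli [6] constructed the Gibbs measure for such a **fixed** cross-section, for all positive and small negative $\beta$. They note that single curves would be preferable, but have infinite energy. Lions and Majda [7] treat nearly parallel filaments, which cannot fold.
* In **two** dimensions, Sauzedde [8] renormalised the analogous energy and proved exponential integrability at **small** coupling. He leaves open both arbitrary coupling and dimension three, where he expects further counterterms.
* Magnetic Laplacians with a free field potential have been constructed in two dimensions [9, 10].
* Related three-dimensional constructions are the Edwards polymer measure [11], whose interaction is repulsive, and the Abelian Higgs field [12], which has a stabilising quartic term. The filament has neither feature.

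To my knowledge, the limit $\varepsilon\to0$ of $\mu^\varepsilon_{\beta,T}$ was not known to exist for any $\beta>0$.

### New results

**Theorem 1 (construction).** Let $\beta,T>0$ and $r>3/2$. As $\varepsilon\to0$, the law of $(B,\xi)$ under $\mu^\varepsilon_{\beta,T}$ converges weakly on $C([0,T];\mathbb R^3)\times H^{-r}$. The limit $\mu_{\beta,T}$ does not depend on $\rho$. Moreover,
$$\log Z^\varepsilon_{\beta,T}=-\frac{a_\rho\beta T}{\varepsilon}+\beta^2T\Big(\frac{3}{32\pi^2}\log\frac1{\beta\varepsilon}+b_\rho\Big)+\log\mathcal Z(\beta^2T)+o(1).$$
Here $a_\rho=\int|\hat\rho|^2|k|^{-2}\bar dk$, the constant $b_\rho$ depends only on $\rho$, and $\mathcal Z:(0,\infty)\to(0,\infty)$ does not depend on $\rho$.

**Theorem 2 (collapse).** There are absolute constants $c,C,g_0>0$ such that, whenever $g=\beta^2T\ge g_0$,
$$cg^3\le\log\mathcal Z(g)\le Cg^3,\qquad \mu_{\beta,T}\Big(\frac{c}{\beta^3T}\le\operatorname{diam}B[0,T]\le\frac{C\log g}{\beta^3T}\Big)\ge1-\frac1g .$$

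In particular, at any fixed positive temperature the diameter tends to zero as $T\to\infty$.

**Theorem 3 (energy spectrum and singularity).** Let $\mathcal E_K=\frac12\int_{1\le|k|\le K}|k|^{-2}|\mathsf P_k\hat\xi|^2\bar dk$. Then $\mu_{\beta,T}$-almost surely, as $K=2^n\to\infty$,
$$\mathcal E_K=\frac{T}{2\pi^2}K-\frac{3\beta T}{16\pi^2}\log K+o(\log K).$$
In particular $\xi\notin H^{-3/2}$ almost surely. For fixed $T$, the laws of $\xi$ under $\mathbf W$ and under the measures $\mu_{\beta,T}$, $\beta>0$, are pairwise singular.

### Method

We write the Gibbs weight as an average of magnetic Feynman–Kac weights, as in the Symanzik representation discussed in [8]. The difficulty is then to prove all exponential moments for the negative part of a renormalised ground state energy. We derive an identity for the quadratic form in which a Cameron–Martin shift enters only through a covariant derivative and, linearly, through its curl. Gaussian isoperimetry then gives the sharp tail.

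The exponential substitution we use is due to Hairer and Labbé [13]. Treating the shift covariantly appears in two dimensions in [10]. Deducing tails from translation estimates follows [14].

## 2. Set-up

Throughout, $\Lambda_L$ is the open ball of radius $L$ about $0$, and $\langle k\rangle=(1+|k|^2)^{1/2}$. Unmarked norms are $L^2$ norms or operator norms on $L^2$. Constants $c,C$ are absolute unless they carry a subscript indicating dependence.

The scaling $B_t\mapsto\beta B_{t/\beta^2}$ changes $(\beta,T,\varepsilon)$ into $(1,\beta^2T,\beta\varepsilon)$. **We therefore take $\beta=1$.**

### Cutoffs and counterterms

A *cutoff* is an even measurable function $m:\mathbb R^3\to[0,2]$ decaying faster than any power. All estimates are uniform in $m$. We write $m\to1$ for any sequence of cutoffs converging pointwise to $1$. The main example is $m_\varepsilon=|\hat\rho(\varepsilon\,\cdot)|^2$. Put
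$$\mathcal H_m=\frac12\int\frac{m(k)}{|k|^2}|\mathsf P_k\hat\xi|^2\,\bar dk,\qquad a(m)=2\int\frac{m(k)}{|k|^2}\,\bar dk,$$
$$b(m,m')=\iint_{|k|,|l|,|k+l|\ge1}\frac{2\operatorname{tr}(\mathsf P_k\mathsf P_l)}{|k|^2|l|^2|k+l|^2}\,m(k)m'(l)\,\bar dk\,\bar dl .$$
Our main object is the finite measure
$$\nu=\nu_m=e^{T\kappa(m)/2-\mathcal H_m}\,\mathbf W,\qquad \kappa(m)=a(m)-b(m,m).$$
We write $\nu[f;S]=\int_Sf\,d\nu$, and $\nu(1)$ for the total mass.

The kernel of $b$ is homogeneous of degree $-6$. Polar coordinates in $\mathbb R^6$ give
$$b(m,m')=\int_{S^5}\Gamma(d\omega)\int_{1/\tau(\omega)}^\infty m(s\omega_1)m'(s\omega_2)\frac{ds}s,\qquad\tau=\min(|\omega_1|,|\omega_2|,|\omega_1+\omega_2|).\tag{1}$$
The density of $\Gamma$ has inverse square singularities on three disjoint submanifolds of codimension three. Hence $\int(1+|\log\tau|)\,d\Gamma<\infty$.

To find the total mass $\gamma$ of $\Gamma$, note that $\mathsf P_k/|k|^2$ is the Fourier transform of $(I+x\otimes x/|x|^2)/(8\pi|x|)$. Twice the trace of the square of this matrix is $3/(16\pi^2|x|^2)$, whose Fourier transform is $3/(8|p|)$. Integrating the kernel over $1\le|k+l|\le e$ gives
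$$\gamma=\int_{1\le|p|\le e}\frac{3}{8|p|^3}\,\bar dp=\frac3{16\pi^2}.$$

Formula (1) and dominated convergence now give, for $N,K\ge1$,
$$d_N:=b(m,m)-b(m(N\cdot),m(N\cdot))\in[0,4\gamma\log N],\qquad d_N\to\gamma\log N\ \text{ as }m\to1,\tag{2}$$
$$b(m_\varepsilon,m_\varepsilon)=\gamma\log\tfrac1\varepsilon+2b_\rho+o(1),\qquad b(1,\mathbf 1_{1\le|k|\le K})=\gamma\log K+O(1).\tag{3}$$

### The magnetic Laplacian

Let $\eta$ be an $\mathbb R^3$-valued white noise on $\mathbb R^3$, independent of $B$. Write $\mathbb P,\mathbb E$ for its law and expectation. Set
$$A=\sqrt m(-i\nabla)\operatorname{curl}(-\Delta)^{-1}\eta .$$
This is a smooth, stationary, divergence-free Gaussian field with spectral density $m(k)\mathsf P_k/|k|^2$. By stochastic Fubini, conditionally on $B$ the integral $\int_0^TA(x+B_t)\circ dB_t$ is centred Gaussian with variance $2\mathcal H_m$. Thus
$$e^{-\mathcal H_m}=\mathbb E\,e^{-i\int_0^TA(x+B_t)\circ dB_t}.$$

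For a smooth real vector field $h$ and a bounded open set $O$, define on $H_0^1(O)$
$$q_h(\psi)=\|(\nabla-iA-ih)\psi\|^2-\kappa(m)\|\psi\|^2,\qquad\lambda_h(O)=-\inf_{\|\psi\|=1}q_h(\psi).$$
Note that $\lambda_h(O)$ increases with $O$. Let $\mathcal L_h$ be the associated Dirichlet operator, and let $P_t^h=e^{-t\mathcal L_h/2}$. We omit $h$ when it is zero.

Let $0=t_0\le\dots\le t_n=T$. Let $f_j$ be bounded functions, and let $F_j$ be bounded smooth vector fields with bounded derivatives. The Feynman–Kac–Itô formula [15] and the Markov property give
$$\begin{aligned}&\int dx\ \nu\Big[\prod_{j=0}^nf_j(x+B_{t_j})\prod_{j=1}^ne^{-i\int_{t_{j-1}}^{t_j}F_j(x+B)\circ dB};\ x+B[0,T]\subset O\Big]\\&\qquad=\mathbb E\int_Of_0\,P^{F_1}_{t_1-t_0}f_1\cdots P^{F_n}_{t_n-t_{n-1}}f_n\,dx .\end{aligned}\tag{4}$$
Both sides continue analytically to complex multiples of the $F_j$. For real $F$, the continued form satisfies $\operatorname{Re}q_{iF}(\psi)=q(\psi)-\|F\psi\|^2$. Therefore
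$$\|P_t^{iF}\|\le e^{t(\lambda(O)+\|F\|_\infty^2)/2}.\tag{5}$$

### Standard tools

We use the following results. For the Gaussian ones see [16, 17].

* **Diamagnetic inequality.** For real $h$, $|\nabla|\phi||\le|(\nabla-ih)\phi|$.
* **IMS localisation.** For $\ell>0$ there are smooth $\chi_z$, $z\in\ell\mathbb Z^3$, supported in $O_z=z+\Lambda_\ell$, with $\sum\chi_z^2=1$ and
$$q_h(\psi)\ge\sum_zq_h(\chi_z\psi)-C_*\ell^{-2}\|\psi\|^2,\tag{6}$$
where $C_*$ is absolute.
* **Borell's inequality.** If a closed set $\mathcal G$ has centred Gaussian measure at least $1/2$, and $\mathcal K$ is the Cameron–Martin unit ball, then $\mathcal G+s\mathcal K$ has measure at least $1-e^{-s^2/2}$.
* **Symmetric convex sets.** These are positively correlated under a centred Gaussian measure (Royen). Their probabilities decrease when an independent centred Gaussian is added (Anderson).
* **Hypercontractivity.** On Wiener chaoses of order at most four, $\|X\|_{L^p}\le Cp^2\|X\|_{L^2}$. If all correlations between two jointly Gaussian spaces are at most $1/2$, then $\mathbb E|XX'|\le\|X\|_{L^{3/2}}\|X'\|_{L^{3/2}}$ for $X,X'$ measurable with respect to the respective spaces.

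## 3. A covariant identity for the quadratic form

### Working at scale $N$

Let $N\ge1$ and $\alpha=N^{-1/2}$. *Working at scale $N$* means replacing
$$A,\ h,\ \psi,\ O\quad\text{by}\quad\alpha A(\cdot/N),\ \ \alpha h(\cdot/N),\ \ \alpha^3\psi(\cdot/N),\ \ NO .$$
This preserves $\|\psi\|$ and $\|\operatorname{curl}h\|$. The new $A$ is the field with cutoff $\tilde m=m(N\cdot)$, built from a rescaled white noise. The form $q_h$ becomes $N^2Q_h$, where
$$Q_h(\psi)=\|(\nabla-i\alpha(A+h))\psi\|^2-(\alpha^2a-\alpha^4b-\alpha^4d_N)\|\psi\|^2,$$
with $a=a(\tilde m)$ and $b=b(\tilde m,\tilde m)$.

For a stationary field $G$, let $G_0$ be its spectral projection onto frequencies $|p|<1$. At scale $N$ define
$$\begin{aligned}\Phi&=\operatorname{curl}(-\Delta)^{-1}(A-A_0),&\sigma&=\mathbb E|A_0(0)|^2,\\V&=|\operatorname{curl}\Phi|^2-(a-\sigma),&Y&=\Delta^{-1}(V-V_0),\\U&=|\nabla Y|^2-b,&\Theta&=\nabla\Delta^{-1}(U-U_0).\end{aligned}$$
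Wick's formula shows that $V$ and $U$ are centred. All these fields are smooth, because $m$ decays rapidly. They satisfy
$$A=A_0+\operatorname{curl}\Phi,\qquad V=V_0+\Delta Y,\qquad U=U_0+\operatorname{div}\Theta.\tag{7}$$

Let $\mathbf X=(A_0,\nabla A_0,\Phi,V_0,U_0,\Theta,Y)$. Define $\|\mathbf X\|_R$ as the sum of the $C^{2/5}(\Lambda_{R+1})$ norms of the first six components and the $C^{4/5}(\Lambda_{R+1})$ norm of $Y$. The last five components are independent of $A_0$.

**Lemma 4.** For $R\ge1$, $\mathbb P(\|\mathbf X\|_R>t)\le CR^3e^{-c\sqrt t}$. For fixed $N$ and $R$, $\mathbf X$ converges in probability in this norm as $m\to1$. The limit does not depend on the sequence.

*Proof.* We bound the Fourier kernels of the chaos components, using
$$\langle\cdot\rangle^{-2}*\langle\cdot\rangle^{-2}\le C\langle\cdot\rangle^{-1},\qquad\langle\cdot\rangle^{-3}*\langle\cdot\rangle^{-3}\le C\langle\cdot\rangle^{-5/2}.$$
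The kernel of $V$ is at most $C\langle k\rangle^{-1}\langle l\rangle^{-1}$. So $V$ has spectral density at most $C\langle p\rangle^{-1}$. The kernel of $\nabla Y$ is at most $Cf(k,l)$, where $f=(\langle k\rangle\langle l\rangle\langle k+l\rangle)^{-1}$. Also $\int f(k,p-k)^2dk\le C\langle p\rangle^{-3}$.

By the product formula, $U$ has components in the fourth and second chaoses. The fourth-order kernel is, before symmetrisation, at most $Cf(k_1,k_2)f(k_3,k_4)$. By Cauchy–Schwarz, the second-order kernel is at most
$$C\int f(k_1,l)f(k_2,-l)\,dl\le C\langle k_1\rangle^{-3/2}\langle k_2\rangle^{-3/2}.$$
Both components therefore have spectral density at most $C\langle p\rangle^{-5/2}$.

Consequently $\Phi$, $\Theta$ and $Y$ have spectral densities at most $C\langle p\rangle^{-4}$, $C\langle p\rangle^{-9/2}$ and $C\langle p\rangle^{-5}$. The other components have bounded variance and spectrum in the unit ball. Each component $G$ thus has bounded variance and satisfies
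$$\mathbb E|G(x)-G(y)|^2\le C|x-y|^{2s},$$
with $s=0.9$ for $Y$ and $s=0.45$ otherwise. Hypercontractivity and Kolmogorov's criterion bound the $L^p(\mathbb P)$ norms of the Hölder norms on a unit ball by $Cp^2$. Markov's inequality and a union bound give the tail estimate.

As $m\to1$, all kernels converge pointwise under the stated majorants. Dominated convergence, applied to the same estimates for differences, gives the convergence. ∎

The next lemma is a form of Young's product estimate.

**Lemma 5.** There are bilinear maps
$$\Pi,\Pi_1,\Pi_2,\Pi_3:\ C^{4/5}(\Lambda_{R+1})\times C^{2/5}(\Lambda_{R+1})\to L^\infty(\Lambda_R),$$
bounded uniformly in $R$, such that $v\,\partial_kG=\partial_k\Pi(v,G)+\Pi_k(v,G)$ in distributions for smooth $v,G$.

*Proof.* Let $\zeta_j$ be a mollifier at scale $2^{-j}$ for $j\ge0$, and let $\zeta_{-1}=0$. Put $v^j=\zeta_j*v$ and $G^j=(\zeta_j-\zeta_{j-1})*G$. Set
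$$\Pi=\sum_jv^jG^j,\qquad\Pi_k=\sum_j\big[(v-v^j)\partial_kG^j-(\partial_kv^j)G^j\big].$$
For $v,G$ of norm one,
$$|G^j|\le C2^{-2j/5},\quad|\nabla G^j|\le C2^{3j/5},\quad|v-v^j|\le C2^{-4j/5},\quad|\nabla v^j|\le C2^{j/5}.$$
Both series converge geometrically, and the identity holds term by term. ∎

**Proposition 6.** Work at a sufficiently large scale $N$, and suppose $\|\mathbf X\|_R\le\alpha^{-1/4}$. There is a field $\Psi$ with $|\Psi-\Phi|\le C\alpha^{3/2}$ on $\Lambda_R$ and the following property. For any smooth real $h$ and any $\phi\in H_0^1(\Lambda_R)$, put
$$\psi=e^{\alpha^2Y}\phi,\qquad D=\nabla-i\alpha(A_0+h),\qquad W=2\Phi\cdot\operatorname{curl}A_0+V_0-\sigma .$$
Then
$$\Big|Q_h(\psi)-\|D\phi\|^2-\alpha^2\!\int(W+2\Psi\cdot\operatorname{curl}h)|\phi|^2\Big|\le C\alpha^{1/2}\big(\|D\phi\|^2+\alpha^2\|\phi\|^2\big).\tag{8}$$
Neither $\Psi$ nor $C$ depends on $h$.

*Proof.* By density, assume $\phi\in C_c^\infty(\Lambda_R)$. Let $w=e^{2\alpha^2Y}$ and $J=\operatorname{Im}(\bar\phi D\phi)$. Then $\operatorname{Im}(\bar\psi D\psi)=wJ$. Integration by parts gives
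$$\|D\psi\|^2=\int w|D\phi|^2-\int w(\alpha^2\Delta Y+\alpha^4|\nabla Y|^2)|\phi|^2 .$$
Expand $\|(D-i\alpha\operatorname{curl}\Phi)\psi\|^2$ and use (7). The divergent constants cancel, leaving
$$Q_h(\psi)=\int w|D\phi|^2-2\alpha\int w\operatorname{curl}\Phi\cdot J+\int w\big[\alpha^2(V_0-\sigma)+\alpha^4(d_N-U_0-\operatorname{div}\Theta)\big]|\phi|^2 .$$

Apply Lemma 5 to $v=w-1$, whose $C^{4/5}$ norm is at most $C\alpha^{7/4}$. This gives
$$w\operatorname{curl}\Phi=\operatorname{curl}\Psi+\mathsf r,\qquad w\operatorname{div}\Theta=\operatorname{div}\Theta'+\mathsf r',$$
with $|\Psi-\Phi|+|\Theta'-\Theta|+|\mathsf r|+|\mathsf r'|\le C\alpha^{3/2}$.

Computing the commutators $[D_k,D_l]$ yields
$$\operatorname{curl}J=\operatorname{Im}(\overline{D\phi}\times D\phi)-\alpha\operatorname{curl}(A_0+h)\,|\phi|^2 .$$
Another integration by parts gives the exact identity
$$Q_h(\psi)=\int\Big[w|D\phi|^2-2\alpha\Psi\cdot\operatorname{Im}(\overline{D\phi}\times D\phi)-2\alpha\,\mathsf r\cdot J+\alpha^4\Theta'\cdot\nabla|\phi|^2+\alpha^2W'|\phi|^2\Big],\tag{9}$$
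where
$$W'=2\Psi\cdot\operatorname{curl}(A_0+h)+w(V_0-\sigma)+\alpha^2(wd_N-wU_0-\mathsf r').$$

The first two terms of the integrand differ from $|D\phi|^2$ by at most $C\alpha^{3/4}|D\phi|^2$. Both $|J|$ and $\frac12|\nabla|\phi|^2|$ are at most $|\phi||D\phi|$, so the next two terms are bounded by $C\alpha^{5/2}|\phi||D\phi|$. Finally, $|W'-W-2\Psi\cdot\operatorname{curl}h|\le C\alpha$. This proves (8). ∎

**Corollary 7.** Fix $L,t>0$ and a smooth real field $F$. As $m\to1$, the operator $P_t^F$ on $L^2(\Lambda_L)$ converges in operator norm, in probability. The limit is positive and injective, and does not depend on the sequence.

*Proof.* Work at scale $N$, with $R=NL$. By Lemma 4, the limit of $\mathbf X$ satisfies $\|\mathbf X\|_R<\alpha^{-1/4}$ with probability tending to one as $N\to\infty$. It suffices to prove convergence on this event, for each large $N$.

The right side of (9) defines a bounded operator $\mathfrak a:H_0^1\to H^{-1}$. Its coefficients depend continuously in $L^\infty$ on $(\mathbf X,d_N)$. By (8), $\mathfrak a+zw$ is uniformly coercive for some constant $z=z(N,F,L)$. Hence the resolvent of $Q_F$, which is
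$$w^{1/2}(\mathfrak a+zw)^{-1}w^{1/2},$$
is norm-continuous in $(\mathbf X,d_N)$. It is positive and injective also at the limiting data. Apply Lemma 4, (2), and the continuous functional calculus. ∎

## 4. The bottom of the spectrum

**Proposition 8.** Let $F$ be a real Schwartz vector field. There is an absolute constant $c_0>0$ such that the following hold.

(a) If $N$ is large and $\|\operatorname{curl}F\|\le N^{3/4}$, then with probability at least $1-e^{-N^{3/2}/2}$,
$$\lambda_F(\Lambda_{N^{-1/2}})\le CN\qquad\text{and}\qquad\lambda_F(\Lambda_{c_0N^{-1/2}})\le0.\tag{10}$$

(b) For $L\ge1$ and $u,t\ge0$,
$$\mathbb P(\lambda_F(\Lambda_L)>u)\le C_FL^3e^{-cu^{3/2}},\qquad\mathbb E\,e^{t\lambda_F(\Lambda_L)}\le C_FL^3e^{Ct^3}.$$

(c) If $u$ is large and $m\ge1/2$ on $\{|k|\le8\pi^2u\}$, then $\mathbb P(\lambda(\Lambda_1)\ge u)\ge e^{-Cu^{3/2}}$.

*Proof.* **(a)** At scale $N$, the ball $\Lambda_{N^{-1/2}}$ becomes $\Lambda_R$ with $R=1/\alpha$. By Lemma 4, stationarity and Markov's inequality, the event
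$$\|\mathbf X\|_R\le\alpha^{-1/4},\qquad\int_{\Lambda_R}\big(|\Phi|^{12}+|W|^{12/7}\big)\le C\alpha^{-3}$$
has probability at least $1/2$.

On this event, consider **any** smooth $h$ with $\|\operatorname{curl}h\|\le3N^{3/4}=3\alpha^{-3/2}$. Hölder's inequality gives
$$\|W+2\Psi\cdot\operatorname{curl}h\|_{L^{12/7}(\Lambda_R)}\le C\alpha^{-7/4}.$$
Put $f=|\phi|$. The Gagliardo–Nirenberg inequality $\|f\|_{24/5}\le C\|f\|^{1/8}\|\nabla f\|^{7/8}$ gives
$$\alpha^2\int|W+2\Psi\cdot\operatorname{curl}h|f^2\le C(\alpha\|f\|)^{1/4}\|\nabla f\|^{7/4}\le\tfrac14\|\nabla f\|^2+C\alpha^2\|f\|^2.$$
By (8) and the diamagnetic inequality,
$$Q_h(\psi)\ge\tfrac12\|\nabla f\|^2-C\alpha^2\|f\|^2 .$$
The right side is at least $-C\alpha^2\|\psi\|^2$. By Poincaré's inequality it is nonnegative for $\psi\in H_0^1(\Lambda_{c_0/\alpha})$, if $c_0$ is small. Since $N^2\alpha^2=N$, this proves (10) with $h$ in place of $F$.

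Return to the original scale. Let $\mathcal G$ be the set of smooth fields $A$ for which (10) holds with $F$ replaced by every smooth $h$ satisfying $\|\operatorname{curl}h\|\le3N^{3/4}$. This set is closed, and we have shown that it has probability at least $1/2$.

Elements of the Cameron–Martin unit ball of $A$ have the form $\sqrt m(-i\nabla)\operatorname{curl}(-\Delta)^{-1}v$ with $\|v\|\le1$. Their curls have norm at most $\sqrt2$. By Borell's inequality, with probability at least $1-e^{-N^{3/2}/2}$ we can write
$$A=A'+h',\qquad A'\in\mathcal G,\qquad\|\operatorname{curl}h'\|\le\sqrt2\,N^{3/4}.$$
Taking $h=h'+F$ proves (a).

**(b)** By (6) with $\ell=N^{-1/2}$,
$$\lambda_F(\Lambda_L)\le\max_z\lambda_F(O_z)+C_*N,$$
where the maximum is over at most $CL^3N^{3/2}$ balls. For large $u$, take $N=cu$ and use (a), stationarity and a union bound. Bounded $u$ is absorbed into $C_F$. Integrating the tail gives the moment bound.

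**(c)** Work at scale $N=8\pi^2u$. The assumption on $m$ gives $\sigma\ge1/(2\pi^2)$. Let $R=M/\alpha$, and let $\phi$ be the real normalised Dirichlet ground state of $-\Delta$ on $\Lambda_R$. For $0<\theta<1$, consider two independent events.

The first is $\|A_0\|_{C^2(\Lambda_{R+1})}\le\theta$. The analogous event on a unit ball has probability bounded below uniformly in $m$, by Anderson's inequality and comparison with the cutoff $2\cdot\mathbf 1_{|k|<1}$. By Royen's inequality, the first event has probability at least $e^{-C_\theta R^3}$.

The second is that the last five components of $\mathbf X$ have total norm at most $\alpha^{-1/4}/2$, that $\int|\Phi|\phi^2\le C$, and that $|\int V_0\phi^2|\le\theta$. The field $V_0$ has bounded spectral density, so $\operatorname{Var}\int V_0\phi^2\le C\|\phi\|_4^4\le CR^{-3}$. Hence the second event has probability at least $1/2$ for large $N$.

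Since $\phi$ is real, $\|D\phi\|^2=\alpha^2(\pi^2M^{-2}+\int|A_0|^2\phi^2)$. On both events, (8) gives
$$Q_0(\psi)\le\alpha^2\big(\pi^2M^{-2}+C\theta-\sigma+C\alpha^{1/2}\big)\le-\frac{\alpha^2}{4\pi^2},$$
once $M$ is fixed large, $\theta$ is fixed small, and $N$ is large. As $\|\psi\|^2\le2$, we obtain $\lambda(\Lambda_1)\ge N/(8\pi^2)=u$ at the original scale. Finally, $R^3=M^3N^{3/2}$. ∎

## 5. Proof of Theorem 1

**Moment bounds.** For $L>0$, let $M_L=8\,\mathbb E e^{T\lambda(\Lambda_{2L})/2}$. If $x\in\Lambda_L$ and $\|B\|_\infty\le L$, then $x+B$ stays in $\Lambda_{2L}$. Hence (4) and (5) give, for $s\le t$,
$$\frac1{|\Lambda_L|}\int_{\Lambda_L}dx\ \nu\Big[e^{\int_s^tF(x+B)\circ dB};\ \|B\|_\infty\le L\Big]\le M_L\,e^{(t-s)\|F\|_\infty^2/2}.\tag{11}$$
By Proposition 8(b), $M_L\le CL^3e^{CT^3}$ for $L\ge1$.

Constant fields $F$ in (11) give
$$\nu(|B_t-B_s|>v,\ \|B\|_\infty\le L)\le6M_L\,e^{-v^2/(6(t-s))}.$$
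Let $[B]=\sup_{s<t}|B_t-B_s|\big/\big(T^{1/6}(t-s)^{1/3}\big)$. If $[B]\ge v$, then some dyadic interval of length $2^{-n}T$ has an increment exceeding $cv\sqrt T\,2^{-n/3}$. Summing over these intervals gives
$$\nu([B]\ge v,\ \|B\|_\infty\le L)\le CM_Le^{-cv^2}.$$
(For bounded $v$, use (11) with $F=0$ instead.)

We have $\|B\|_\infty\le\sqrt T\,[B]$. So on $\{[B]\le2v\}$ we may take $L=1+2v\sqrt T$. Summing over dyadic ranges of $[B]$ removes the restriction on $\|B\|_\infty$:
$$\nu([B]\ge v)\le Ce^{CT^3-cv^2}\qquad(v\ge0).\tag{12}$$
In particular, $\nu(1)\le Ce^{CT^3}$ uniformly in the cutoff.

**Tightness.** By (12), the laws of $B$ are tight. Next apply (11) with $F=\pm e_j\cos(k\cdot x)$ and $F=\pm e_j\sin(k\cdot x)$, where $e_j$ are the coordinate vectors. Translating the path does not change $|\hat\xi(k)|$, so
$$\sup_k\nu\big[|\hat\xi(k)|^2;\ \|B\|_\infty\le L\big]\le C_TM_L .$$
This bounds $\nu[\|\xi\|^2_{H^{-r'}};\|B\|_\infty\le L]$ for $3/2<r'<r$. On this event $\xi$ is supported in $\overline\Lambda_L$. Rellich's theorem and (12) give tightness in $H^{-r}$.

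**Uniqueness of the limit.** Consider the translated pair $(x+B,\ \xi(\cdot-x))$ under $\mathbf 1_{\Lambda_1}(x)\,dx\otimes\nu$. These finite measures are also tight. Their limit points are determined by the integrals of
$$\exp\Big(i\sum_j\theta_j\cdot(x+B_{t_j})-i\langle\xi(\cdot-x),F\rangle\Big),$$
with $\theta_j\in\mathbb R^3$ and $F$ real and Schwartz.

Restrict such an integral to $\{x+B[0,T]\subset\Lambda_L\}$. By (12), the error tends to zero as $L\to\infty$, uniformly in $m$. The restricted integral has the form (4). The random variable on the right of (4) converges in probability by Corollary 7. It is bounded by $|\Lambda_L|e^{T\lambda_F(\Lambda_L)/2}$, which is bounded in $L^2(\mathbb P)$ by Proposition 8(b).

The integrals therefore converge as $m\to1$, to limits independent of the sequence. Translating back by the starting point is a continuous operation. So the law of $(B,\xi)$ under $\nu_m$ converges weakly to a finite measure. Call its mass $\mathcal Z(T)$.

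**Positivity.** For bounded $f$ on $\Lambda_L$ with $\|f\|=1$, formula (4) and Cauchy–Schwarz in $x$ give
$$\mathbb E\langle f,P_Tf\rangle\le\nu(1).\tag{13}$$
Corollary 7 and Fatou's lemma imply $\mathcal Z(T)>0$. The normalised measures therefore converge.

Finally, $Z^\varepsilon_{1,T}=e^{-T\kappa(m_\varepsilon)/2}\nu_{m_\varepsilon}(1)$ and $a(m_\varepsilon)=2a_\rho/\varepsilon$. The expansion follows from (3) and scaling. ∎

## 6. Proof of Theorem 2

Let $T$ be large. By Theorem 1, we may choose $\rho$ supported in $\Lambda_1$ with $\hat\rho\ge0$. We prove the estimates for $m=m_\varepsilon$ and all sufficiently small $\varepsilon$, depending on $T$. They pass to the limit because the event in the theorem is closed.

Write $\Lambda=\Lambda_{2T^3}$, $\lambda=\lambda(\Lambda)$ and $G=\mathbb Ee^{T\lambda/2}$. All semigroups in this section act on $L^2(\Lambda)$. Proposition 8(c), with $u$ a small multiple of $T^2$, gives an absolute $c_1>0$ such that
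$$G\ge e^{c_1T^3}.\tag{14}$$

**Step 1: the partition function.** We claim that
$$\nu(1)\ge T^{-C}G.\tag{15}$$
Work at scale $N=T^{64}$, with $R=2T^3N$. Then $\alpha^{-1/4}=T^8$. The event $\{\|\mathbf X\|_R>T^8\}$ has probability at most $e^{-cT^4}$. By Cauchy–Schwarz and Proposition 8(b), it contributes at most $1$ to $G$. So does the event $\{\lambda<0\}$.

Outside these events, a normalised ground state $\psi=e^{\alpha^2Y}\phi$ has $Q_0(\psi)\le0$. Then (8) gives $\|\nabla\phi\|\le C\alpha^{3/4}$. Also $\|\psi-\phi\|\le C\alpha^{7/4}$. Hence at least half of $\|\psi\|^2$ lies in the span of the Dirichlet eigenfunctions of $-\Delta$ on $\Lambda_R$ with eigenvalue at most $1$.

There are at most $CR^3\le T^C$ such eigenfunctions. Call them $f_n$ after scaling back. Outside the two events,
$$e^{T\lambda/2}\le2\sum_n\langle f_n,P_Tf_n\rangle.$$
By (13), $G\le2+T^C\nu(1)$, which proves (15). Together, (12), (14) and (15) give the bounds on $\log\mathcal Z$.

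**Step 2: the lower bound on the diameter.** Use (11) with $F=0$ and $L=\theta/T$. Then apply Proposition 8(a) with $c_0N^{-1/2}=2\theta/T$. For small fixed $\theta$,
$$\nu(\|B\|_\infty\le\theta/T)\le8+8\big(\mathbb Ee^{T\lambda(\Lambda_1)}\big)^{1/2}e^{-(c_0T/2\theta)^3/4}\le9 .$$
This is at most $e^{-cT^3}\nu(1)$.

**Step 3: distant balls decorrelate.** We claim there is an absolute $\delta>0$ such that, for $\varepsilon\le\ell\le1$ and $|z-z'|\ge64\ell$,
$$\mathbb E\,e^{T(\lambda(O_z)+\lambda(O_{z'}))/4}\le Ge^{-2\delta T^3}.\tag{16}$$

By gauge invariance, $\lambda(O_z)$ depends only on the restriction of $\operatorname{curl}A=\rho_\varepsilon*\mathsf P\eta$ to $O_z$. Here $\mathsf P$ is the projection onto divergence-free fields. A field $\mathsf Pf$ is harmonic outside the support of $f$. So $\lambda(O_z)$ is measurable with respect to the variables $\langle\eta,v\rangle$, where $v\in L^2$ is harmonic on $\{|x-z|>2\ell\}$.

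The expansion of such a $v$ in spherical harmonics contains only the powers $|x-z|^{-n-1}$ with $n\ge1$. Hence
$$\int_{|x-z|\ge32\ell}|v|^2\le\tfrac1{16}\|v\|^2 .$$
Every point is at distance at least $32\ell$ from $z$ or from $z'$. Thus $|\langle v,v'\rangle|\le\frac12\|v\|\|v'\|$ for fields $v,v'$ associated with $z,z'$. By hypercontractivity, stationarity and $O_0\subset\Lambda$, the left side of (16) is at most $(\mathbb Ee^{3T\lambda/8})^{4/3}$.

Now split according to whether $\lambda\le c_1T^2$. Hölder's inequality, (14) and Proposition 8(b) give
$$\mathbb Ee^{3T\lambda/8}\le e^{3c_1T^3/8}+G^{3/4}\,\mathbb P(\lambda>c_1T^2)^{1/4}\le G^{3/4}e^{-cT^3}.$$
This proves (16).

**Step 4: there is only one deep well.** Fix $\ell$ by $C_*\ell^{-2}=\delta T^2$. Call $z\in\ell\mathbb Z^3$ *deep* if $O_z$ meets $\Lambda$ and $\lambda(O_z\cap\Lambda)>\lambda-2\delta T^2$. Let $\mathcal D$ be the union of the balls $O_z$ with $z$ deep. Since $\lambda(O_z\cap\Lambda)\le\lambda$ for every $z$, (6) gives
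$$q(\psi)+\lambda\|\psi\|^2\ge\delta T^2\|\psi\|^2-2\delta T^2\|\mathbf 1_{\mathcal D}\psi\|^2.\tag{17}$$
In particular, $\mathcal D$ is nonempty.

If $z$ and $z'$ are both deep, then
$$e^{T\lambda/2}\le e^{\delta T^3}e^{T(\lambda(O_z)+\lambda(O_{z'}))/4}.$$
There are at most $T^C$ pairs, so (16) yields
$$\mathbb E\big[e^{T\lambda/2};\ \operatorname{diam}\mathcal D>66\ell\big]\le Ge^{-cT^3}.\tag{18}$$

**Step 5: the semigroup is confined.** Let $d\ge3(66\ell+1/T)$, $S=\Lambda_{1/T}$ and $S'=\Lambda\setminus\Lambda_d$. We claim that if $\operatorname{diam}\mathcal D\le66\ell$, then
$$\|\mathbf 1_SP_t\mathbf 1_{S'}\|\le Ce^{t\lambda/2-cTd}\qquad(t>0).\tag{19}$$

We use exponential weights in the manner of Agmon and Davies. Let $\varphi$ be real and Lipschitz, and let $\|f\|=1$. Put $\psi_t=e^{\varphi-t\lambda/2}P_tf$ and $y(t)=\|\psi_t\|^2$. Then
$$y'=-q(\psi_t)-\lambda y+\||\nabla\varphi|\psi_t\|^2.$$

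Suppose first that $t\le d/T$. Take $\varphi=T\operatorname{dist}(\cdot,S')$, with $f$ supported in $S'$. Then $y(0)=1$ and $y'\le T^2y$, so $y(t)\le e^{Td}$. On $S$ we have $\varphi\ge Td-1$, and (19) follows.

Suppose next that $t\ge d/T$. Take $\varphi=\vartheta\min(\operatorname{dist}(\cdot,\mathcal D),d/3)$, where $\vartheta^2=\delta T^2/2$. Since $\varphi=0$ on $\mathcal D$, we have $\|\mathbf 1_{\mathcal D}\psi_t\|\le1$. By (17), $y'\le-\vartheta^2y+4\vartheta^2$. Thus
$$y(t)\le e^{2\vartheta d/3-\vartheta^2t}+4 .$$
One of the sets $S,S'$, call it $S''$, is at distance at least $d/3$ from $\mathcal D$. Therefore
$$e^{-t\lambda}\|\mathbf 1_{S''}P_t\|^2\le e^{-\vartheta^2t}+4e^{-2\vartheta d/3}.$$
Since $P_t$ is self-adjoint, this proves (19).

**Step 6: the upper bound on the diameter.** Average the starting point over $S$ in (4). By (18) and (19), for $0<t\le T$,
$$\begin{aligned}\nu\big(|B_t|>d+1/T,\ \|B\|_\infty\le T^3\big)&\le T^C\,\mathbb E\|\mathbf 1_SP_t\mathbf 1_{S'}P_{T-t}\|\\&\le T^CG\,(e^{-cTd}+e^{-cT^3}).\end{aligned}$$
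Take $d=C'T^{-1}\log T$ with $C'$ large. By (15), the last expression is at most $T^{-13}\nu(1)$. Sum this bound over the at most $T^{11}$ times in $T^{-10}\mathbb Z\cap(0,T]$.

By (12), $[B]\le T^2$ outside a set of mass at most $e^{-cT^4}$. When $[B]\le T^2$, we have $\|B\|_\infty\le T^3$, and $B$ moves by at most $1/T$ in any time interval of length $T^{-10}$. Hence
$$\nu(\|B\|_\infty>d+2/T)\le2T^{-2}\nu(1).$$
Together with Step 2 and scaling, this proves the theorem. ∎

## 7. Proof of Theorem 3

Let $K\ge3$ and $\chi=\mathbf 1_{1\le|k|\le K}$, so that $\mathcal E_K=\mathcal H_\chi$. Let $m=\mathbf 1_{|k|\le n}$ with $n\ge K$. For $|s|\le1$, the function $m+s\chi$ is a cutoff. Since $a$ is linear and $b$ is symmetric and bilinear,
$$\nu_m\Big[e^{-s(\mathcal E_K-\frac T2a(\chi)+Tb(m,\chi))}\Big]=e^{Ts^2b(\chi,\chi)/2}\,\nu_{m+s\chi}(1).\tag{20}$$
For $s=\pm(\log K)^{-1/2}$, the right side is at most $C_T$, by (3) and (12). Also $a(\chi)=(K-1)/\pi^2$.

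The functional $\mathcal E_K$ is continuous on $H^{-r}$, and Section 5 proved convergence for every sequence $m\to1$. Letting $n\to\infty$ and using (3), we obtain
$$\int\exp\bigg(\frac{\big|\mathcal E_K-\frac{TK}{2\pi^2}+\gamma T\log K\big|}{\sqrt{\log K}}\bigg)\,d\mu_{1,T}\le C_T .$$
Borel–Cantelli gives the expansion along any geometric sequence of values of $K$. Scaling gives it for every $\beta>0$, since changing the lower frequency limit alters $\mathcal E_K$ only by a finite random constant.

The expansion implies $\mathcal E_{2K}-\mathcal E_K\sim TK/(2\pi^2)$. So every large dyadic shell contributes at least $cT$ to $\|\xi\|^2_{H^{-3/2}}$, and this norm is infinite.

The almost sure limit of $(\mathcal E_K-TK/(2\pi^2))/\log K$ along $K=2^n$ is $-\gamma\beta T$. It distinguishes all values $\beta>0$. Under $\mathbf W$, apply (20) with $m=0$ and $s=(\log K)^{-1/2}$. Borel–Cantelli shows that the lower limit of the same quantity is nonnegative. The laws are therefore pairwise singular. ∎

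## 8. Remarks

**Positive temperature is necessary.** Let $\beta<0$ and let $\rho$ be radial. Choose a smooth compactly supported field $F=f(|x|)\,e_3\times x$ with $F'=\rho*F\ne0$. Cauchy–Schwarz gives
$$\mathcal H^\varepsilon\ge c_F\,\varepsilon^{-1}\Big(\int_0^TF'(B_t/\varepsilon)\cdot dB_t\Big)^2.$$
Condition on the height of $B$ and on its distance from the axis. The integral is then centred Gaussian with variance $\int_0^T|F'(B_t/\varepsilon)|^2dt$. This variance exceeds $T\|F'\|_\infty^2/2$ with positive probability. Hence $Z^\varepsilon_{\beta,T}=\infty$ for all small $\varepsilon$.

**What is not proved.** We do not identify the constant in $\log\mathcal Z(g)\asymp g^3$, or close the logarithmic gap in the diameter. Theorem 3 concerns the laws of the current. We do not prove that, in the limit, the current is a function of the path alone.
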